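\documentclass[11pt]{amsart}
\usepackage{a4wide,amsmath,amssymb,amsthm,enumitem,hyperref}

\newcommand{\G}{\mathbf{G}}
\newcommand{\B}{\mathbf{B}}
\newcommand{\T}{\mathbf{T}}
\newcommand{\U}{\mathbf{U}}
\newcommand{\K}{\mathbf{K}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bc}{\mathbf{c}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\La}{\mathsf{L}}
\newcommand{\Ql}{\overline{\mathbb{Q}}_\ell}
\newcommand{\Irr}{\operatorname{Irr}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\IH}{\mathit{IH}}

\theoremstyle{definition}
\newtheorem{definition}{Definition}[section]
\newtheorem{example}[definition]{Example}
\newtheorem{remark}[definition]{Remark}
\theoremstyle{plain}
\newtheorem{theorem}[definition]{Theorem}
\newtheorem{lemma}[definition]{Lemma}
\newtheorem{proposition}[definition]{Proposition}
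\newtheorem{corollary}[definition]{Corollary}
\newtheorem{theo}{Theorem}
\renewcommand{\thetheo}{\Alph{theo}}
\numberwithin{equation}{section}

\begin{document}

\title{Shintani descent and optimal character bounds for field automorphisms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $G$ be a quasi-simple group of Lie type over $\mathbb{F}_q$ and let $x$ be an automorphism whose field part has order $r$. We show that the extensions of an $x$-invariant character $\chi\in\Irr(G)$ have absolute value at most $\chi(1)^{1/r}\exp(C(\log_q\chi(1))^{1/4})$ at $x$, for an absolute constant $C$. Both exponents are optimal. As an application, products of outer conjugacy classes of hyperbolic signature are equidistributed.
\end{abstract}

\maketitle

\section*{Introduction}

\subsection*{Character bounds for groups of Lie type}

Given an element $x$ of an almost quasi-simple group, it is a basic problem to find the smallest exponent $\alpha$ such that $|\chi(x)|\le\chi(1)^\alpha$ holds, up to a small error, for all irreducible characters $\chi$. We refer to \cite{Ti,La} for this problem and its applications. The model result is due to Fomin--Lulov \cite{FL}: if all cycles of $x\in\mathfrak{S}_n$ have length $r$, then $|\chi(x)|$ is at most $\chi(1)^{1/r}$ times a factor polynomial in $n$.

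For groups of Lie type, Gluck \cite{Gl} bounded the ratios $|\chi(x)|/\chi(1)$. Bezrukavnikov--Liebeck--Shalev--Tiep \cite{BLST} and Taylor--Tiep \cite{TT} found sharp exponents for many elements in good characteristic, with an error depending on the rank. The following bound from \cite{LT} is uniform in all parameters.

\begin{theo}[Larsen--Tiep]\label{A}
There is a constant $c>0$ such that $|\chi(g)|\le\chi(1)^{1-c\log|g^G|/\log|G|}$ for all quasi-simple groups $G$ of Lie type, all $g\in G$ and all $\chi\in\Irr(G)$.
\end{theo}

These exponential bounds concern inner and diagonal automorphisms. Guralnick--Larsen--Tiep \cite{GLT} allow almost simple classical groups $G$ and obtain the exponent $\varepsilon$ whenever $|C_G(x)|\le|G|^{\delta(\varepsilon)}$. This covers field automorphisms of sufficiently large order, but does not determine the exponent for any given order. In this article we determine it for field and graph-field automorphisms of all orders, in all types and characteristics.

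\subsection*{Field automorphisms}

Let $\G$ be a simple, simply connected algebraic group with a Steinberg endomorphism $F$ such that $G=\G^F$ is perfect, and let $q=q(F)$ be the associated parameter. The quotient of $\Aut(G)$ by the subgroup induced by algebraic automorphisms of $\G$ is cyclic. We call the order of $x\in\Aut(G)$ in this quotient the \emph{field degree} of $x$. If $\chi\in\Irr(G)$ is $x$-invariant, then $\hat\chi$ denotes an extension to $G\rtimes\langle x\rangle$. The number $|\hat\chi(x)|$ does not depend on the extension.

\begin{theo}[see Theorem \ref{main}]\label{B}
There is an absolute constant $C$ such that
$$|\hat\chi(x)|\le\chi(1)^{1/r}\exp\bigl(C(\log_q\chi(1))^{1/4}\bigr)$$
for all $G$ as above, all $x\in\Aut(G)$ of field degree $r$ and all $x$-invariant $\chi\in\Irr(G)$.
\end{theo}

In particular $|\hat\chi(x)|\le C_\varepsilon\chi(1)^{(1+\varepsilon)/r}$ for every $\varepsilon>0$, where $C_\varepsilon$ depends only on $\varepsilon$. In bounded rank the error factor is bounded. The Steinberg character shows that $1/r$ cannot be lowered, and unipotent characters of $\SL_n(q)$ show that $1/4$ cannot be lowered for any $r\geq2$, see Section \ref{sec:optimal}.

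For a general element of an outer coset the best exponent can be smaller than $1/r$. Some generator of $\langle x\rangle$ is the restriction of a Steinberg endomorphism $F_0$ which commutes with $F$ and has parameter $q^{1/r}$. Then $F$ acts on $G_0=\G^{F_0}$ as an algebraic automorphism $y$. Theorem \ref{transfer} shows that, up to the error factor above, the best exponent for $x$ on $G$ is exactly $1/r$ times the best exponent for $y$ on $G_0$. Hence the problem for arbitrary automorphisms is reduced to algebraic ones, and bounds such as Theorem \ref{A} carry over with their exponent divided by $r$. We obtain no new bounds for automorphisms of field degree $1$.

\subsection*{Shintani descent}

Shintani \cite{Shi} expressed the values of characters of $\GL_n(q^r)$ on the coset of a field automorphism through characters of $\GL_n(q)$. Digne--Michel \cite{DM} developed this descent for reductive groups. Shoji \cite{Sho} computed it for groups with connected centre, under mild conditions on the characteristic and for sufficiently divisible $r$; see also \cite{De}. We need every $r$, and groups with disconnected centre, but only the following identity. Here $\Irr_\bc(\G^F)$ is the set of characters which Lusztig's classification attaches to a two-sided cell $\bc$.

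\begin{theo}[see Theorem \ref{reciprocity}]\label{C}
If $F$ and $E$ are commuting Steinberg endomorphisms of $\G$, then for every cell $\bc$ we have
$$\sum_{\chi\in\Irr_\bc(\G^F)^{E}}|\hat\chi(E)|^2=\sum_{\rho\in\Irr_\bc(\G^E)^{F}}|\hat\rho(F)|^2.$$
\end{theo}

To prove this, we view a character as a local system on $\G$ and describe its cell without reference to the Steinberg endomorphism. The idea that cells govern sheaves on all Frobenius cosets simultaneously is taken from Lusztig's work on categorical centres \cite{Lu16}. Theorem \ref{B} then follows from an estimate for the degrees in a cell which is uniform in the rank.

\subsection*{Applications to products of conjugacy classes}

The following is a counterpart for outer cosets of the counting results of Liebeck--Shalev \cite{LS} on Fuchsian groups. It needs no hypothesis on the centralizers.

\begin{theo}[see Theorem \ref{products}]\label{D}
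Fix $k$. Let $S=G/Z(G)$, and let $x_1,\dots,x_k\in\Aut(S)$ have product in $S$ and field degrees $r_i$ with $\sum_i(1-1/r_i)>2$. If the $y_i\in x_i^S$ are independent and uniformly distributed, then $y_1\cdots y_k=1$ with probability $(1+o(1))/|S|$, uniformly as $|S|\to\infty$.
\end{theo}

For instance, if $S$ is large enough then $x^S\cdot x^S$ is the whole coset $Sx^2$ for \emph{every} automorphism $x$ of field degree at least $5$.

\section{Cells and local systems}

We begin by fixing notation and recalling the part of Lusztig's classification that we use. We then recover the cell of a character from its local system.

\subsection{Steinberg endomorphisms}\label{sec:steinberg}

Throughout, $\G$ is a simple, simply connected algebraic group over $\overline{\mathbb{F}}_p$. Let $\mathfrak{A}$ be the group of abstract automorphisms of $\G$ generated by its bijective endomorphisms. There is a homomorphism $q(\cdot):\mathfrak{A}\to\mathbb{R}_{>0}$ with cyclic image whose kernel consists of the algebraic automorphisms and which sends the standard $p$-power Frobenius to $p$. The Steinberg endomorphisms are the elements $F$ with $q(F)>1$. They satisfy $q(F)\geq\sqrt2$, and they are Frobenius endomorphisms unless $\G^F$ is a Suzuki or Ree group. If $G=\G^F$ is perfect, then
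$$\Aut(G/Z(G))\cong\Aut(G)\cong C_{\mathfrak{A}}(F)/\langle F\rangle,$$
see \cite[Sections 1.15 and 2.5]{GLS}. With $q=q(F)$, the field degree of $x\in\Aut(G)$ is therefore the order of $q(x)$ in the finite cyclic group $q(\mathfrak{A})/\langle q\rangle$.

\begin{lemma}\label{generator}
If $x\in\Aut(G)$ has field degree $r$, then there is an integer $j$ coprime to $|G\rtimes\langle x\rangle|$ such that $x^j$ is the restriction of a Steinberg endomorphism $F_0$ with $FF_0=F_0F$ and $q(F_0)=q^{1/r}$.
\end{lemma}

\begin{proof}
Both $q(x)$ and $q^{1/r}$ generate the subgroup of order $r$ of $q(\mathfrak{A})/\langle q\rangle$. So $q(x)^j\in q^{1/r}\langle q\rangle$ for all $j$ in some residue class prime to $r$. Choose $j$ in this class coprime to $|G\rtimes\langle x\rangle|$, and multiply a lift of $x^j$ by a suitable power of $F$.
\end{proof}

\subsection{Cells}\label{sec:cells}

Fix a prime $\ell\ne p$ and identify $\Ql$ with $\mathbb{C}$. Let $\B=\T\U$ be a Borel subgroup, with Weyl group $W$ and positive roots $\Phi^+$. For a Kummer local system $\cL$ of rank one on $\T$, let $\Phi_\cL$ be the set of roots along whose coroot $\cL$ is trivial. Let $W_\cL$ be the Coxeter group defined by $\Phi_\cL^+=\Phi_\cL\cap\Phi^+$, and let $\Omega_\cL$ be the group of elements of $W$ stabilizing $\cL$ and $\Phi_\cL^+$.

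Consider a pair $\xi=(w,\cL)$ with $w\in W$. The map $u\dot wtu'\mapsto t$ pulls $\cL$ back to a local system $\cL_w$ on $\B w\B$. We denote by $K_\xi$ its intersection cohomology complex, extended by zero to $\G$. It is equivariant for $(\B,w\cL)$ on the left and for $(\B,\cL)$ on the right.

Write $w=w_1z$ with $z\in W_\cL$ and $w_1\Phi_\cL^+\subseteq\Phi^+$, and use the same notation for $\xi'=(w',\cL')$. We put $\xi'\preceq\xi$ if there is $v\in W$ with
$$v\cL=\cL',\qquad v\Phi_\cL^+=\Phi_{\cL'}^+,\qquad z'\le_{LR}vzv^{-1}.$$
Here $\le_{LR}$ is the two-sided Kazhdan--Lusztig preorder, for which the longest element is minimal. The equivalence classes of $\preceq$ are called \emph{cells}. A cell is thus given by $\cL$, up to $W$, and an $\Omega_\cL$-orbit of two-sided cells of $W_\cL$. Let $m:\G\times\G\to\G$ be the multiplication. The decomposition theorem and the description of the canonical basis of the monodromic Hecke algebra give the following, see \cite[Section 1]{Lu19} and \cite{LY}.

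\begin{lemma}\label{ideal}
For all pairs $\xi$ and $\eta$, the complex $m_!(K_\xi\boxtimes K_\eta)$ lies in the triangulated category generated by the $K_\zeta$ with $\zeta\preceq\xi$.
\end{lemma}

Let $F$ be a Steinberg endomorphism stabilizing $\T$ and $\B$. If $F^*\cL\cong w\cL$, then $\cL$ defines a character $\theta$ of $\T^{wF}$ and a local system on the Deligne--Lusztig variety $X(w)$. We let $\IH_\xi$ be the intersection cohomology of $\overline{X(w)}$ with these coefficients, a graded $\G^F$-module. Otherwise we put $\IH_\xi=0$.

Suppose that $F$ is a Frobenius endomorphism. Choose a regular embedding $\G\subseteq\tilde\G$ and a character $\tilde\chi\in\Irr(\tilde\G^F)$ above $\chi\in\Irr(\G^F)$. Jordan decomposition attaches to $\tilde\chi$ a semisimple element $\tilde s$ of the dual group and a unipotent character of its centralizer. The image $s$ of $\tilde s$ in the adjoint group $\G^*$ corresponds to a local system $\cL$. The family of the unipotent character corresponds to a two-sided cell of $W_\cL$; we normalize this so that the trivial character corresponds to the longest element. The resulting cell $\bc(\chi)$ does not depend on $\tilde\chi$, since two choices differ by a linear character trivial on $\G^F$.

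\begin{theorem}[Lusztig]\label{lusztig}
Let $F$ be a Frobenius endomorphism. Then $\chi$ occurs in $\IH_\xi$ for some $\xi\in\bc(\chi)$. If $\chi$ occurs in $\IH_\xi$, then $\bc(\chi)\preceq\xi$.
\end{theorem}

\begin{proof}
For $\tilde\G$ this is contained in \cite[Theorems 3.8, 4.23, 5.25 and 6.17]{Lu84}. The varieties $X(w)$ are the same for $\G$ and $\tilde\G$, and $\theta$ extends to the corresponding torus of $\tilde\G^F$. The modules $\IH_\xi$ are therefore the restrictions of those for $\tilde\G$, and the claim follows.
\end{proof}

For a cell $\bc$, take $\phi\in\Irr(W_\cL)$ in one of the corresponding families and put
$$A(\bc)=|\Phi^+|-a_{\phi\otimes\mathrm{sgn}},$$
where $a$ is Lusztig's invariant for $W_\cL$. This number does not involve $F$. The degree polynomial of $\tilde\chi$ has degree $A(\bc(\chi))$, see \cite[4.26]{Lu84} and \cite[Chapter 4]{GM}.

\subsection{The local system of a character}

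Let $F$ be any Steinberg endomorphism. The Lang map $\La_F(a)=a^{-1}F(a)$ is a Galois covering for the left action of $\G^F$. Hence
$$\La_{F*}\Ql=\bigoplus_{\chi\in\Irr(\G^F)}V_\chi\otimes\cV_\chi,$$
where $V_\chi$ affords $\chi$ and $\cV_\chi$ is a local system on $\G$. Right translation shows that $\cV_\chi$ is equivariant for the action $y\mapsto g^{-1}yF(g)$ of $\G$. We write $K(f(y))$ for the pullback of a complex $K$ along a morphism $f$.

\begin{definition}
Let $\Sigma(\chi)$ be the set of pairs $\xi$ such that $H_c^*(\G,\cV_\chi(y)\otimes K_\xi(gyh))\neq0$ for some $g,h\in\G$.
\end{definition}

Replacing $(\T,\B)$ by a conjugate pair replaces each $K_\xi$ by a translate, and so does not change $\Sigma(\chi)$. When studying a single $F$ we may therefore assume that it stabilizes $\T$ and $\B$.

\begin{lemma}\label{occurs}
We have $H_c^*(\G,\cV_\chi\otimes K_\xi)\neq0$ if and only if $\chi$ occurs in $\IH_\xi$.
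\end{lemma}

\begin{proof}
By the projection formula, this space is the multiplicity space of $\chi$ in $H_c^*(\G,\La_F^*K_\xi)$. As $\La_F(ab)=b^{-1}\La_F(a)F(b)$, the complex $\La_F^*K_\xi$ is right $\B$-equivariant with respect to $(w\cL)^{-1}\otimes F^*\cL$. If this local system is non-trivial, then the direct image with compact support under $\G\to\G/\B$ vanishes. Otherwise $\La_F^*K_\xi$ is, up to shift, the pullback of the complex defining $\IH_\xi$. Since $\B$ is connected, we get a $\G^F$-equivariant spectral sequence with terms $\IH_\xi^i\otimes H_c^j(\B)$, where $\G^F$ acts trivially on the second factor. If the $\chi$-isotypic part is non-zero, its term with $i$ and $j$ maximal survives.
\end{proof}

\begin{proposition}\label{translate}
If $\xi\in\Sigma(\chi)$, then $\chi$ occurs in $\IH_\zeta$ for some $\zeta\preceq\xi$.
\end{proposition}

\begin{proof}
Let $\xi=(w,\cL)$. By the equivariance of $\cV_\chi$ there is $h\in\G$ such that
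$$R_h:=R\Gamma_c(\G,K_\xi(y)\otimes\cV_\chi(yh))\neq0.$$
Let $h\in\B v\B$ and $\U'=F^{-1}(\U\cap\dot v^{-1}\U^-\dot v)$. The map
$$\B\times\U'\to\B v\B,\qquad(b,u)\mapsto b\dot vF(u),$$
is a universal homeomorphism. It pulls $(v^{-1}\cL)_v$ back to $\cL\boxtimes\Ql$. On $\G\times\B\times\U'$ we substitute $y'=uyb$. Then $yb\dot vF(u)=u^{-1}y'\dot vF(u)$, and the equivariance of the two complexes gives
$$K_\xi(y)\otimes\cL(b)\otimes\cV_\chi(yb\dot vF(u))\cong K_\xi(y')\otimes\cV_\chi(y'\dot v).$$
Restricting to a fixed $(b,u)$ shows that $R_{\dot v}\cong R_h\ne0$. Taking cohomology over the whole product shows that
$$R\Gamma_c\bigl(\G,m_!(K_\xi\boxtimes M)\otimes\cV_\chi\bigr)\cong R_{\dot v}\otimes R\Gamma_c(\B\times\U')\neq0,$$
where $M$ is the extension by zero of $(v^{-1}\cL)_v$. Now $M$ lies in the triangulated category generated by the $K_\eta$. By Lemma \ref{ideal} there is $\zeta\preceq\xi$ with $H_c^*(\G,K_\zeta\otimes\cV_\chi)\neq0$, and Lemma \ref{occurs} applies.
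\end{proof}

Together with Theorem \ref{lusztig} and Lemma \ref{occurs} this yields:

\begin{corollary}\label{least}
If $F$ is a Frobenius endomorphism, then $\bc(\chi)$ is the least cell meeting $\Sigma(\chi)$.
\end{corollary}

\section{Shintani descent}

The goal of this section is Theorem \ref{C}. Along the way we extend the definition of $\bc(\chi)$ to the Suzuki and Ree groups.

\subsection{Comparing two Steinberg endomorphisms}

\begin{lemma}\label{compare}
Let $F$ and $F'$ be Steinberg endomorphisms, $\chi\in\Irr(\G^F)$ and $\rho\in\Irr(\G^{F'})$. If $H_c^*(\G,\cV_\chi\otimes\cV_{\bar\rho})\neq0$, then $\Sigma(\rho)\subseteq\Sigma(\chi)$.
\end{lemma}

\begin{proof}
The map $(a,a')\mapsto(a'^{-1}a,\La_{F'}(a))$ from $\G\times\G$ to itself is the quotient by the diagonal left action of $\G^{F'}$. Its composite with
$$\pi:(g,y)\mapsto(y,\,gyF'(g)^{-1})$$
is $\La_{F'}\times\La_{F'}$. Hence $\pi$ is finite \'etale and $\pi_*\Ql=\bigoplus_\psi\cV_{\bar\psi}\boxtimes\cV_\psi$, where $\psi$ runs over $\Irr(\G^{F'})$.

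Let $\xi\in\Sigma(\rho)$, and let $K$ be a translate of $K_\xi$ with $H_c^*(\G,\cV_\rho\otimes K)\neq0$. By the projection and K\"unneth formulas, $H_c^*(\G\times\G,\pi^*(\cV_\chi\boxtimes K))$ has the non-zero summand
$$H_c^*(\G,\cV_\chi\otimes\cV_{\bar\rho})\otimes H_c^*(\G,\cV_\rho\otimes K).$$
By base change for $(g,y)\mapsto g$, there is $g\in\G$ such that $H_c^*(\G,\cV_\chi(y)\otimes K(gyF'(g)^{-1}))\neq0$. Thus $\xi\in\Sigma(\chi)$.
\end{proof}

Now let $F$ and $E$ be commuting Steinberg endomorphisms. We use the same letters for the automorphisms they induce on $\G^E$ and $\G^F$. For $a\in\G$ we have $\La_F(a)\in\G^E$ if and only if $aE(a)^{-1}\in\G^F$. The set of these $a$ is stable under left translation by $\G^F$ and right translation by $\G^E$. By Lang's theorem, $a\mapsto\La_F(a)$ is the quotient by the first action and $a\mapsto aE(a)^{-1}$ is the quotient by the second. For $\rho\in\Irr(\G^F)^E$ we can therefore define a function on $\G^E$ by
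$$t_\rho(\La_F(a))=\hat\rho(aE(a)^{-1}E).$$
By the orthogonality relations on the coset $\G^FE$, the $t_\rho$ form an orthonormal basis of the space of functions on $\G^E$ invariant under $y\mapsto g^{-1}yF(g)$, $g\in\G^E$. This is Shintani descent, see \cite{DM}. Note that $t_\rho(1)=\hat\rho(E)$.

Since $F$ and $FE$ agree on $\G^E$, the functions $t_\chi$ with $\chi\in\Irr(\G^{FE})^E$ form a second orthonormal basis of the same space.

\begin{proposition}\label{linked}
Let $\rho\in\Irr(\G^F)^E$ and $\chi\in\Irr(\G^{FE})^E$. If $\langle t_\rho,t_\chi\rangle\neq0$, then $\Sigma(\rho)=\Sigma(\chi)$.
\end{proposition}

\begin{proof}
Consider the variety
$$Z=\{(a,b)\in\G\times\G\mid\La_F(a)=\La_{FE}(b)\}.$$
The group $\G^F\times\G^{FE}$ acts on it by left translation, and $E$ acts diagonally. A point $(a,b)$ is fixed by $(h,g)\circ E$ for some $(h,g)$ if and only if $\La_F(a)\in\G^E$, and then $(h,g)=(aE(a)^{-1},bE(b)^{-1})$. Consequently,
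$$|\G^F|\,|\G^{FE}|\,|\G^E|\,\langle t_\rho,t_\chi\rangle=\sum_{h,g}\hat\rho(hE)\,\overline{\hat\chi(gE)}\,\bigl|Z^{(h,g)\circ E}\bigr|.$$
Each $(h,g)\circ E$ is a finite endomorphism, some power of which is a Frobenius endomorphism. The Lefschetz formula holds for such maps, see \cite[Section 2.2]{DMR}. The right-hand side is therefore the alternating trace of $E^*\circ z$ on $H_c^*(Z)$, where
$$z=\sum_{h,g}\hat\rho(hE)\,\overline{\hat\chi(gE)}\,(h,g)^{-1}.$$
The coefficient of $(h,g)^{-1}$ is a matrix coefficient of $\rho\otimes\bar\chi$, so $z$ annihilates all other isotypic components. Hence $\rho\otimes\bar\chi$ occurs in $H_c^*(Z)$. Its multiplicity space is $H_c^*(\G,\cV_\rho\otimes\cV_{\bar\chi})$, and Lemma \ref{compare} gives $\Sigma(\chi)\subseteq\Sigma(\rho)$. The same argument applied to the complex conjugate identity gives the other inclusion.
\end{proof}

\subsection{The reciprocity formula}

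If $\G^F$ is a Suzuki or Ree group, then $F^2$ is a Frobenius endomorphism. Proposition \ref{linked} with $E=F$ shows that for each $\rho\in\Irr(\G^F)$ there is $\chi\in\Irr(\G^{F^2})$ with $\Sigma(\rho)=\Sigma(\chi)$. By Corollary \ref{least} there is a least cell meeting $\Sigma(\rho)$, and we take this as the definition of $\bc(\rho)$. For every Steinberg endomorphism $F$ we put
$$\Irr_\bc(\G^F)=\{\chi\in\Irr(\G^F)\mid\bc(\chi)=\bc\}.$$

\begin{theorem}\label{reciprocity}
Let $F$ and $E$ be commuting Steinberg endomorphisms and let $\bc$ be a cell. Then the sets $\Irr_\bc(\G^F)^E$, $\Irr_\bc(\G^{FE})^E$ and $\Irr_\bc(\G^E)^F$ have the same cardinality, and
$$\sum_{\chi\in\Irr_\bc(\G^F)^{E}}|\hat\chi(E)|^2=\sum_{\rho\in\Irr_\bc(\G^E)^{F}}|\hat\rho(F)|^2.$$
\end{theorem}

\begin{proof}
Denote the left-hand side by $P(F,E)$. By Proposition \ref{linked}, basis elements belonging to different cells are orthogonal. So the functions attached to $\Irr_\bc(\G^F)^E$ and to $\Irr_\bc(\G^{FE})^E$ are two orthonormal bases of the same subspace. The sum of $|t(1)|^2$ over an orthonormal basis of a space of functions does not depend on the basis. Hence $P(F,E)=P(FE,E)$. On $\G^{FE}$ the automorphisms $E$ and $F$ are inverse to each other, so $P(FE,E)=P(FE,F)$. Exchanging $E$ and $F$ in the first step gives $P(FE,F)=P(E,F)$. The same three steps give the equality of the cardinalities.
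\end{proof}

\subsection{Suzuki and Ree groups}

Let $\G^F$ be a Suzuki or Ree group. Its characters are known and fall into families indexed by the $F$-stable cells, see \cite{Lu84} and \cite[Chapters 2 and 4]{GM}. Let $\bc'(\chi)$ be the cell indexing the family of $\chi$. The degree polynomial of $\chi$ has degree $A(\bc'(\chi))$, and $\chi$ has non-zero scalar product with an almost character $R_\phi$ for some $\phi\in\Irr(W_\cL)$ belonging to $\bc'(\chi)$.

\begin{lemma}\label{suzuki}
We have $\bc(\chi)=\bc'(\chi)$.
\end{lemma}

\begin{proof}
By the description of the stalks of $K_\xi$ in \cite[Chapter 1]{Lu84}, the Euler characteristic of $\IH_{(w_1z,\cL)}$ is $\pm\sum_{y\in W_\cL}P_{y,z}(1)R_{w_1y}(\theta)$. Here the $P_{y,z}$ are the Kazhdan--Lusztig polynomials of $W_\cL$ and the $R_w(\theta)$ are Deligne--Lusztig characters. The elements $\sum_yP_{y,z}(1)y$, with $z$ in or below the two-sided cell of $\phi$, span an ideal of $\mathbb{C}W_\cL$ containing the block of $\phi$. So $R_\phi$ is a linear combination of the corresponding Euler characteristics, and $\chi$ occurs in some $\IH_\xi$ with $\xi\preceq\bc'(\chi)$. This shows $\bc(\chi)\preceq\bc'(\chi)$. It now suffices to show that the maps $\bc$ and $\bc'$ have fibres of the same size, since summing a strictly increasing function on cells over all $\chi$ then forces equality.

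By Theorem \ref{reciprocity} we have $|\Irr_\bc(\G^F)|=|\Irr_\bc(\G^{F^2})^F|$. By transport of structure this is $0$ unless $\bc$ is $F$-stable. Fix the $W$-orbit of $\cL$; the two maps assign it to the same characters. The groups $W_\cL$ that occur are products of symmetric groups or of type $B_2$, $G_2$ or $F_4$. If an $F$-stable cell contains only one character of $W_\cL$, then both fibres have size $1$. Outside type $F_4$ there is at most one further cell, so its two fibres have the same size as well.

In type $F_4$ there are three further $F$-stable cells. Their families in $\G^{F^2}$ have $4$, $21$ and $4$ unipotent characters, of which $2$, $13$ and $2$ are fixed by $F$, see \cite[Theorem 2.5]{Ma}. These are the sizes of the corresponding families of the Ree group.
\end{proof}

\section{Character degrees in a cell}

In this section we show that a cell contains few characters and that their degrees are close to $q^{A(\bc)}$. All implied constants are absolute.

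\subsection{Unipotent characters of classical groups}

\begin{lemma}\label{hooks}
Let $H$ be $\GL_m(Q)$, $\operatorname{GU}_m(Q)$, or a symplectic or special orthogonal group of rank $m\ge4$ over $\mathbb{F}_Q$. Let $\psi$ be a unipotent character of $H$ whose degree polynomial has degree $A_\psi$. Then there is an integer $u\geq1$ with the following properties.
\begin{enumerate}[label=(\alph*)]
\item We have $u\le\sqrt{2m}$ and $u\le1+(8A_\psi)^{1/4}$.
\item The degree polynomial has the form $\psi(1)=Q^a2^{-b}|H|_{p'}/\prod_j(Q^{h_j}\pm1)$, where each $h\geq1$ occurs at most $8hu$ times among the $h_j$.
\item In the linear and unitary cases, $b=0$ and $\psi$ is alone in its family. In the other cases, $0\le b\le2u+1$ and the family has at most $2^{2u+1}$ members.
\end{enumerate}
\end{lemma}

\begin{proof}
In the linear and unitary cases let $\lambda$ be the partition labelling $\psi$. Otherwise $\psi$ is labelled by a symbol with entries $z_1\le z_2\le\cdots$, and the symbols in its family have the same entries. The symbol with rows $\{z_1,z_3,\dots\}$ and $\{z_2,z_4,\dots\}$ gives a bipartition $(\lambda^1,\lambda^2)$ of $m$, which labels a character $\phi$ of the Weyl group in this family. We then let $\lambda=\lambda^1\cup\lambda^2$. In all cases let $u$ be the number of distinct non-zero parts of $\lambda$.

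(a) We have $u(u+1)/2\le m$. Put
$$e=\sum_{i<j}\lambda_i\lambda_j=\tfrac12\Bigl(m^2-\sum_i\lambda_i^2\Bigr).$$
Then $e\geq\sum_{i<j\le u}ij\geq(u-1)^4/8$, so it suffices to show that $A_\psi\geq e$. In the linear and unitary cases $A_\psi=e$. Otherwise $A_\psi=N-a_{\phi\otimes\mathrm{sgn}}\geq N-b_{\phi\otimes\mathrm{sgn}}$, where $N$ is the number of positive roots. By the formulas for $b$-invariants in \cite[Chapter 5]{GP},
$$b_{\phi\otimes\mathrm{sgn}}=\sum_i\lambda_i^2-m+\delta.$$
In types $B$ and $C$ we have $N=m^2$ and $\delta\le m$, so $A_\psi\geq2e$. In type $D$ we have $N=m^2-m$ and $\delta=\min(|\lambda^1|,|\lambda^2|)\le e$, so $A_\psi\geq e$.

(b), (c) We use the hook formulas, see \cite{Ol}. For a partition, the $h_j$ are the hook lengths. In a $\beta$-set of $\lambda$, a hook of length $h$ is a pair $(c-h,c)$ with $c$ in the set and $c-h\geq0$ outside it. Each such interval contains one of the $u$ hooks of length $1$, and each of these lies in at most $h$ intervals of length $h$. So there are at most $hu$ hooks of length $h$.

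For a symbol, the $h_j$ are the lengths of the hooks and cohooks, and $b$ lies between $0$ and the number of entries occurring only once. Let $\kappa(i)\le2$ be the multiplicity of $i$ among the entries. There are
$$\sum_{c\geq h}\kappa(c)\,(2-\kappa(c-h))$$
hooks and cohooks of length $h$. Call $i\geq1$ a \emph{step} if $\kappa(i)>0$ and $\kappa(i-1)<2$. If $z_l$ is the first occurrence of a step $i$, then $i-1$ does not lie in the row $\{\dots,z_{l-2},z_l,z_{l+2},\dots\}$. Thus distinct steps give distinct removable boxes of $\lambda^1$ or $\lambda^2$, and there are at most $2u$ steps.

If the term indexed by $c$ is non-zero, then the least entry greater than $c-h$ is a step in $(c-h,c]$. As each term is at most $4$, the sum is at most $8hu$. Finally, if $\kappa(i)=1$ and $i$ is not the largest entry, then the next entry is a step. So at most $2u+1$ entries occur only once. A symbol with given entries is determined by the rows in which these lie, which proves (c).
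\end{proof}

\subsection{A uniform estimate}

\begin{proposition}\label{size}
There is an absolute constant $C_0$ with the following property. Let $F$ be a Steinberg endomorphism with $q=q(F)$, let $\bc$ be a cell with $A=A(\bc)$, and let $\chi\in\Irr_\bc(\G^F)$. Then
$$\bigl|\log\chi(1)-A\log q\bigr|\le C_0A^{1/4}\qquad\text{and}\qquad|\Irr_\bc(\G^F)|\le\exp(C_0A^{1/4}).$$
\end{proposition}

\begin{proof}
If $A=0$, then $\Phi_\cL$ is the whole root system. As $\G$ is simply connected, $\cL$ is trivial, and $\Irr_\bc(\G^F)$ consists of the trivial character. We may thus assume that $A\geq1$ and ignore bounded terms.

Suppose that $\G$ has rank at most $8$. Then the size of a geometric Lusztig series and the ratio $\tilde\chi(1)/\chi(1)$ are bounded. Only finitely many degree polynomials occur, and their non-zero roots are roots of unity. Since $q\geq\sqrt2$, the number $\log(\chi(1)/q^A)$ is bounded. By Lemma \ref{suzuki} this includes the Suzuki and Ree groups.

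From now on $\G$ has rank at least $9$. Let $\tilde\chi$, $\tilde s$ and $s$ be as in Section \ref{sec:cells}, and let $F^*$ be the Frobenius endomorphism of $\G^*$. Let $\K$ be a general linear, symplectic or special orthogonal group with adjoint quotient $\G^*$. Lift $F^*$ to $\K$, and lift $s$ to an element $\dot s$ with $F^*(\dot s)=\pm\dot s$.

The group $\bH=C_\K^\circ(\dot s)$ is a product of at most two symplectic or orthogonal groups and of general linear groups, which we call \emph{blocks}. There is one block for each eigenvalue $t$ of $\dot s$ in type $A$, and one for each pair of eigenvalues $t\neq t^{-1}$ in the other types. An $F^*$-orbit of $d$ blocks of size $m$ contributes a factor $\GL_m(q^d)$ or $\operatorname{GU}_m(q^d)$ to $\bH^{F^*}$. Its eigenvalues satisfy $t^{q^d\pm1}=\pm1$, so there are at most $4q^d$ orbits of length $d$.

Write $\bH^{F^*}=\prod_iH_i$, where $H_i$ is defined over $\mathbb{F}_{q^{d_i}}$. By Jordan decomposition there are unipotent characters $\psi_i$ of the $H_i$ such that
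$$\tilde\chi(1)=|\K^{F^*}|_{p'}\prod_i\frac{\psi_i(1)}{|H_i|_{p'}}\qquad\text{and}\qquad A=N'+\sum_id_iA_{\psi_i},$$
where $N'$ is the number of positive roots of $\K$ which are not roots of $\bH$. Symplectic and orthogonal factors of rank at most $3$ contribute only bounded terms, and we discard them. For the other factors let $m_i$, $u_i$ and $b_i$ be as in Lemma \ref{hooks}.

The polynomial $|\K^{F^*}|_{p'}$ is a product of factors $q^j\pm1$ in which each $j$ occurs at most twice. For $0<\tau\le1/2$ we have $|\log(1\pm\tau)|\le2\tau$ and $\sum_hh\tau^h\le4\tau$. Lemma \ref{hooks}(b) therefore gives
\begin{equation}\label{error}
\bigl|\log\tilde\chi(1)-A\log q\bigr|\le O(1)+\sum_ib_i\log2+64\sum_iu_iq^{-d_i}.
\end{equation}
By Lemma \ref{hooks}(a), each $u_i$ is $O(A^{1/4})$. This bounds the contribution of the symplectic and orthogonal factors and that of the orbit of one largest block.

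Let $n_1\geq n_2\geq\cdots$ be the sizes of the blocks and put $R=\sum_{j\geq2}n_j$. Then
$$A\geq N'\geq\sum_{j<l}n_jn_l\geq n_1R+\tfrac12(R^2-n_1R)\geq\tfrac12R^2.$$
The remaining factors have $b_i=0$ and $\sum m_i\le R$. By the Cauchy--Schwarz inequality they satisfy
$$\sum u_iq^{-d_i}\le\Bigl(\sum2m_i\Bigr)^{1/2}\Bigl(\sum_{d\geq1}4q^dq^{-2d}\Bigr)^{1/2}\le2\sqrt{2R}=O(A^{1/4}).$$
Hence the right-hand side of \eqref{error} is $O(A^{1/4})$.

Put $\omega=|\Omega_\cL|=|C_{\G^*}(s):C_{\G^*}^\circ(s)|$. Outside type $A$ we have $\omega\le4$. In type $A$, $\omega$ is the order of a group of scalars permuting the eigenvalues of $\dot s$, so $\omega\le R+1$. In both cases $\log\omega=O(A^{1/4})$. The restriction of $\tilde\chi$ to $\G^F$ is a sum of at most $\omega$ conjugate irreducible characters, see \cite{Lu88}. This proves the first claim.

The geometric class of $s$ contains at most $\omega$ rational classes. For each of them, all characters in the rational series lie below the series of one fixed lift $\tilde s$, and at most $\omega$ families in the latter give rise to $\bc$. By Lemma \ref{hooks}(c) each family has at most $\exp(O(A^{1/4}))$ members. Hence $|\Irr_\bc(\G^F)|\le\omega^3\exp(O(A^{1/4}))$, which proves the second claim.
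\end{proof}

\begin{corollary}\label{Alog}
If $\chi(1)>1$, then $A(\bc(\chi))=O(\log_q\chi(1))$.
\end{corollary}

\begin{proof}
Let $A=A(\bc(\chi))\geq1$. Proposition \ref{size} gives $\log_q\chi(1)\geq A/2$ unless $A^{3/4}\log q\le2C_0$. In that case $A$ and $q$ are bounded, and $\log_q\chi(1)\geq\log_q2$.
\end{proof}

\section{Character bounds}

We now combine the results of the last two sections to prove Theorems \ref{B} and \ref{D}.

\subsection{Transfer of character bounds}

\begin{theorem}\label{transfer}
There is an absolute constant $C$ with the following property. Let $F$ and $F_0$ be commuting Steinberg endomorphisms with parameters $q$ and $q_0$, where $q=q_0^r$ for an integer $r\geq1$. Let $x$ be the restriction of $F_0$ to $G=\G^F$, and let $y$ be the restriction of $F$ to $G_0=\G^{F_0}$. Let $0\le\alpha\le1$ and $M\geq1$.
\begin{enumerate}[label=(\alph*)]
\item If $|\hat\rho(y)|\le M\rho(1)^\alpha$ for all $\rho\in\Irr(G_0)^y$, then every $\chi\in\Irr(G)^x$ satisfies
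$$|\hat\chi(x)|\le M\chi(1)^{\alpha/r}\exp\bigl(C(\log_q\chi(1))^{1/4}\bigr).$$
\item If $|\hat\chi(x)|\le M\chi(1)^{\alpha/r}$ for all $\chi\in\Irr(G)^x$, then every $\rho\in\Irr(G_0)^y$ satisfies
$$|\hat\rho(y)|\le M\rho(1)^{\alpha}\exp\bigl(C(\log_{q_0}\rho(1))^{1/4}\bigr).$$
\end{enumerate}
\end{theorem}

\begin{proof}
In (a) we may assume that $\chi(1)>1$. Put $\bc=\bc(\chi)$, $A=A(\bc)$ and $D=\exp(C_0A^{1/4})$. Theorem \ref{reciprocity} and Proposition \ref{size} for $G_0$ give
$$|\hat\chi(x)|^2\le\sum_{\rho\in\Irr_\bc(G_0)^y}|\hat\rho(y)|^2\le D\,M^2(Dq_0^A)^{2\alpha}.$$
Proposition \ref{size} for $G$ gives $q_0^A\le(D\chi(1))^{1/r}$. So $|\hat\chi(x)|\le MD^{5/2}\chi(1)^{\alpha/r}$, and Corollary \ref{Alog} completes the proof of (a).

For (b) let $\rho(1)>1$, and define $A$ and $D$ from $\bc(\rho)$. The same results give $|\hat\rho(y)|^2\le DM^2(Dq^A)^{2\alpha/r}$ and $q^{A/r}\le D\rho(1)$. We conclude as before.
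\end{proof}

\begin{theorem}\label{main}
Let $G=\G^F$ be perfect and let $x\in\Aut(G)$ have field degree $r$. Then every $\chi\in\Irr(G)^x$ satisfies
$$|\hat\chi(x)|\le\chi(1)^{1/r}\exp\bigl(C(\log_q\chi(1))^{1/4}\bigr).$$
\end{theorem}

\begin{proof}
Choose $j$ as in Lemma \ref{generator}. Then $\hat\chi(x)$ is the value at $x^j$ of a Galois conjugate of $\hat\chi$, which has the same degree. Apply Theorem \ref{transfer}(a) to $x^j$ with $\alpha=M=1$.
\end{proof}

\begin{remark}
Let $X$ be any finite group with $G\unlhd X$, let $x\in X$, and let $\psi\in\Irr(X)$ lie above $\chi\in\Irr(G)$. An irreducible constituent of $\psi$ on $G\langle x\rangle$ either vanishes at $x$ or extends a conjugate of $\chi$. So $|\psi(x)|$ is at most $\psi(1)/\chi(1)$ times the bound of Theorem \ref{main}.
\end{remark}

\subsection{Optimality}\label{sec:optimal}

Suppose that $F=F_0^r$, so that $x=F_0|_G$ is a field or graph-field automorphism and $y=1$. Theorem \ref{reciprocity} then reads
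\begin{equation}\label{pure}
\sum_{\chi\in\Irr_\bc(G)^x}|\hat\chi(x)|^2=\sum_{\rho\in\Irr_\bc(G_0)}\rho(1)^2.
\end{equation}

\begin{example}\label{steinberg}
The Steinberg character $\mathrm{St}$ is alone in its cell. Hence \eqref{pure} recovers the known value $|\widehat{\mathrm{St}}(x)|=q_0^{|\Phi^+|}=\mathrm{St}(1)^{1/r}$. The exponent $1/r$ is therefore attained for every such pair $(G,x)$.
\end{example}

\begin{example}
Fix a prime power $q_0$ and $r\geq2$. Let $G=\SL_n(q)$ and $G_0=\SL_n(q_0)$ with $n=t(t+1)/2$. Let $\chi$ and $\rho$ be their unipotent characters labelled by the partition $(t,t-1,\dots,1)$. Both are alone in their cell, so $|\hat\chi(x)|=\rho(1)$. By the hook formula,
$$\frac{|\hat\chi(x)|}{\chi(1)^{1/r}}=\prod_{i=1}^n\frac{1-q_0^{-i}}{(1-q^{-i})^{1/r}}\cdot\prod_h\frac{(1-q^{-h})^{1/r}}{1-q_0^{-h}},$$
where $h$ runs over the hook lengths. The first product exceeds $\prod_{i\ge1}(1-2^{-i})>1/4$. Each factor of the second is at least $1+q_0^{-h}$, and there are $t$ hooks of length $1$. Since $\log_q\chi(1)\le n^2\le t^4$, we obtain
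$$|\hat\chi(x)|\geq\tfrac14\,\chi(1)^{1/r}\,(1+q_0^{-1})^{(\log_q\chi(1))^{1/4}}.$$
Letting $t\to\infty$ shows that the error factor in Theorem \ref{main} is optimal up to the value of $C$.
\end{example}

\subsection{Products of conjugacy classes}

Let $S=G/Z(G)$ with $G=\G^F$ perfect. We identify $S$ with its group of inner automorphisms. We need the following result of Liebeck--Shalev \cite[Theorem 1.1]{LS}: for fixed $t>1$ and quasi-simple groups $H$,
\begin{equation}\label{zeta}
\sum_{1\neq\rho\in\Irr(H)}\rho(1)^{-t}\to0\qquad\text{as }|H|\to\infty.
\end{equation}

\begin{theorem}\label{products}
Fix $k$. Let $x_1,\dots,x_k\in\Aut(S)$ have field degrees $r_1,\dots,r_k$. Suppose that $x_1\cdots x_k\in S$ and that
$$\mu:=\sum_{i=1}^k\Bigl(1-\frac1{r_i}\Bigr)-2>0.$$
Let $\mathbb{P}$ be the probability that $y_1\cdots y_k=1$ for independent, uniformly distributed $y_i\in x_i^S$. Then $|S|\,\mathbb{P}\to1$ as $|S|\to\infty$, uniformly in the $x_i$.
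\end{theorem}

\begin{proof}
Put $X=\langle S,x_1,\dots,x_k\rangle$ and $c_i=|S|^{-1}\sum_{s\in S}sx_is^{-1}\in\mathbb{C}X$. Each $c_i$ commutes with $S$, and so preserves the $\chi$-isotypic component of the regular representation of $X$ for every $\chi\in\Irr(S)$. It also maps this component to that of ${}^{x_i}\chi$, so it acts as zero unless $\chi$ is $x_i$-invariant. In the invariant case the component is an orthogonal sum of extensions of $\chi$ to $S\langle x_i\rangle$, and $c_i$ has norm $|\hat\chi(x_i)|/\chi(1)$ on it.

The product $c=c_1\cdots c_k$ is central in $\mathbb{C}S$, and $\mathbb{P}$ is its coefficient at $1$. Thus $|S|\,\mathbb{P}=\sum_\chi\chi(1)\chi(c)$, and Theorem \ref{main} yields
$$\bigl|\,|S|\,\mathbb{P}-1\bigr|\le\sum_{1\neq\chi\in\Irr(S)^X}\chi(1)^{-\mu}\exp\bigl(kC(\log_q\chi(1))^{1/4}\bigr).$$

Let $R$ be the least common multiple of the $r_i$. The group $X$ contains an element of field degree $R$. By Lemma \ref{generator} it contains the automorphism induced by some $F_0$ commuting with $F$ and with $q_0=q(F_0)=q^{1/R}$. Put $G_0=\G^{F_0}$. By Theorem \ref{reciprocity} we have $|\Irr_\bc(G)^{F_0}|\le|\Irr_\bc(G_0)|$ for each cell. Using Proposition \ref{size} and $\mu\le k$, we find a constant $C_k$ such that
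\begin{equation}\label{sum}
\bigl|\,|S|\,\mathbb{P}-1\bigr|\le\sum_{1\neq\rho\in\Irr(G_0)}q^{-\mu A_\rho}\exp\bigl(C_kA_\rho^{1/4}\bigr),
\end{equation}
where $A_\rho=A(\bc(\rho))\geq1$.

The elements $q(x_i)$ generate a cyclic group of order $R$ modulo $\langle q\rangle$, and their product is trivial. Translation by $q(x_i)$ is a permutation of this group of sign $(-1)^{R-R/r_i}$. Hence $\mu R=\sum_i(R-R/r_i)-2R$ is even, and so $\mu R\geq2$. We also have the classical bound $\mu\geq1/42$.

It suffices to show that \eqref{sum} tends to $0$ along sequences in which $|G_0|$ is bounded or tends to infinity. In the first case the rank is bounded, so $q\to\infty$, and \eqref{sum} has a bounded number of terms, each tending to $0$. In the second case $G_0$ is eventually quasi-simple, and its least non-trivial degree tends to infinity by \eqref{zeta}. By Proposition \ref{size} we then have $A_\rho\log q_0\to\infty$, and therefore $A_\rho^{1/4}=o(A_\rho\log q_0)$, uniformly in $\rho$. As $q^{-\mu A_\rho}\le q_0^{-2A_\rho}$, the term indexed by $\rho$ is eventually at most $\rho(1)^{-3/2}$. The claim follows from \eqref{zeta}.
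\end{proof}

\begin{corollary}
Let $x\in\Aut(S)$ have field degree $r\geq2$ and put $k=\max(2,7-r)$. The product of $k$ independent random elements of $x^S$ takes each value in $Sx^k$ with probability $(1+o(1))/|S|$, uniformly as $|S|\to\infty$. In particular, $(x^S)^k=Sx^k$ for all but finitely many $S$.
\end{corollary}

\begin{proof}
An element $w\in Sx^k$ has field degree $r/\gcd(r,k)$. The tuple $(x,\dots,x,w^{-1})$ thus has field degrees $(2,2,2,2,2,2)$, $(3,3,3,3,3)$ or $(4,4,4,4)$ if $r=2$, $3$ or $4$. For $r\geq5$ it has field degrees $(r,r,r)$ or $(r,r,r/2)$. In each case $\mu>0$. The distribution of the product is invariant under conjugation by $S$, so the probability that it equals $w$ is the number $\mathbb{P}$ of Theorem \ref{products}.
\end{proof}

\begin{remark}
Theorem \ref{products} fails for $\mu=0$. Let $F=F_0^2$ and let $x_1=\dots=x_4=x$ be the involution induced by $F_0$. Then $|S|\,\mathbb{P}=\sum_{\chi\in\Irr(S)^x}\hat\chi(x)^4/\chi(1)^2$, and all terms are non-negative. By Example \ref{steinberg} the Steinberg character contributes $1$, as does the trivial character. Hence $|S|\,\mathbb{P}\geq2$.
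\end{remark}

\end{document}
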